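\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\def\R{{\mathbb R}}\def\N{{\mathbb N}}
\def\cS{{\mathcal S}}\def\cC{{\mathcal C}}
\def\e{\varepsilon}
\def\norm#1{\Vert #1\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The Yomdin-Gromov algebraic lemma at infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C64, 14P10, 26E10}
\keywords{Yomdin-Gromov parametrization, o-minimality, quasianalytic classes}

\begin{abstract}
The Yomdin-Gromov lemma covers a bounded definable set by finitely many charts whose derivatives are bounded up to a given finite order $r$. Binyamini and Novikov showed that in any o-minimal structure the charts can be taken cellular.

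We characterize the o-minimal structures over $\R$ in which this holds with $r=\infty$. The necessary and sufficient condition involves only functions of one variable. A polynomially bounded structure satisfies it exactly when it is generated by functions obeying the natural derivative bounds, and the condition passes to the Pfaffian closure. All statements also hold with Gevrey bounds. They apply to quasianalytic Denjoy-Carleman classes, generalized power series and multisummable series.
\end{abstract}
\maketitle

\section{The Yomdin-Gromov lemma at infinite order}

Put $I=(0,1)$ and let $\norm{\cdot}$ be the supremum norm. A family of $C^\infty$ maps $f$ on a box is \emph{uniformly smooth} if each $\norm{D^\alpha f}$ is bounded over the family. It is \emph{mild}, in the sense of Pila \cite{pila}, if in addition there are $A,K$ with
\begin{equation}\label{eq:mild}
 \norm{D^\alpha f}\le \alpha!\,(A|\alpha|^K)^{|\alpha|}\qquad\text{for all }\alpha\ne0 .
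\end{equation}

The algebraic lemma is due to Yomdin \cite{yomdin} and Gromov \cite{gromov} for semialgebraic sets, and to Pila and Wilkie \cite{pw} for o-minimal structures. We start from the form given by Binyamini and Novikov. A \emph{basic cell} $\cC\subset\R^n$ is a product of copies of $I$ and $\{0\}$. A continuous map $\cC\to\R^n$ is \emph{cellular} if its $i$-th component depends only on $x_1,\dots,x_i$ and is strictly increasing in $x_i$.

\begin{Thm}[\cite{bn}]\label{thm:bn}
Let $r\in\N$, and let $X\subset I^n$ and $F:X\to I^q$ be definable in an o-minimal structure. Then $X$ is covered by the images of finitely many definable cellular $C^r$ maps $\phi:\cC\to X$ with $\norm{D^\alpha(\phi,F\circ\phi)}\le\alpha!$ for $|\alpha|\le r$.
\end{Thm}

These charts change with $r$. We ask when a single finite collection of cellular charts has bounded derivatives of all orders.

\begin{Rem}[Earlier work]
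For an individual set, smooth charts come from resolution of singularities: see \cite{jmt} for $\R_{\rm an}$, \cite{rsw} for quasianalytic classes, and also \cite{ciray}. Such charts are neither cellular nor uniform in families. Uniform mild parametrizations were constructed by Binyamini and Novikov \cite{ccs} in $\R_{\rm an}$, with $K=2$, and by Van Hille \cite{vh} for power-subanalytic sets, with any $K>1$. These are the results closest to ours, and both use preparation theorems special to the structure. The polynomial bounds of \cite{cpw,bnz,carmon} concern charts that depend on $r$.
\end{Rem}

\subsection{Statement of the main result}

All structures are o-minimal expansions of the real field, and definability is with parameters. The paper has two readings. The word \emph{regular} means either ``uniformly smooth'' throughout, or ``mild'' throughout. Let $E:I\to I$ be the mild increasing bijection
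\[
 E(t)=\big(1+e^{1/t-1/(1-t)}\big)^{-1},
\]
and let $E$ act on a basic cell through each factor $I$.

\begin{Def}
A \emph{regular cellular parametrization} of a definable map $F:X\to I^q$ is a finite collection of maps $\phi=\psi\circ E:\cC\to X$ whose images cover $X$, such that $\psi$ is definable and cellular and $(\phi,F\circ\phi)$ is regular.

A smooth function $f:I^m\to\R$ is \emph{weakly regular} if the bounds defining regularity hold with $x^\alpha(1-x)^\alpha D^\alpha f$ in place of $D^\alpha f$ (compare \cite{cpw}).
\end{Def}

Sets correspond to constant $F$. The maps $\phi$ are cellular, and they are definable whenever $\exp$ is.

\begin{Thm}\label{thm:main}
For an o-minimal structure $\cS$ the following are equivalent.
\begin{enumerate}
\item[(a)] Every definable $F:X\to I^q$ with $X\subset I^n$, for all $n$ and $q$, has a regular cellular parametrization.
\item[(b)] For every definable family $f_\lambda:I\to I$ there are $c>0$ and a definable family of intervals $J_\lambda\subset I$ of length $c$ such that the family $f_\lambda|_{J_\lambda}$ is regular.
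\end{enumerate}
If $\cS$ is polynomially bounded, they are also equivalent to the following.
\begin{enumerate}
\item[(c)] $\cS$ is generated by weakly regular functions.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:pfaff}
If $\cS$ satisfies {\rm(a)}, then so does its Pfaffian closure.
\end{Thm}

\begin{Cor}
Uniformly smooth cellular parametrizations exist in every polynomially bounded structure generated by $C^\infty$ functions on closed cubes, such as the Denjoy-Carleman structures of \cite{rsw}. Mild cellular parametrizations exist in the structures $\R_{\rm an^*}$ of generalized power series \cite{ds1} and $\R_{\mathcal G}$ of multisummable series \cite{ds2}. The same holds in the Pfaffian closures of all these structures.
\end{Cor}

Indeed, $\R_{\rm an^*}$ and $\R_{\mathcal G}$ are polynomially bounded. Their generators are bounded and holomorphic on products of sectors of radius greater than $1$, so they are weakly mild by the Cauchy estimates. Their Pfaffian closures define $\zeta|_{(1,\infty)}$ and $\Gamma|_{(0,\infty)}$ respectively.

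As in \cite{bn}, one gets uniformity in families by listing the parameters first and restricting the charts to a fiber. In the mild reading, linear subdivision then gives every fiber of dimension $\mu$ a cover by $O(r^{K\mu})$ charts with the bounds of Theorem~\ref{thm:bn}.

\section{Why a hypothesis?}

Theorem~\ref{thm:bn} cannot be extended to $r=\infty$ unconditionally. By Lemma~\ref{lem:scales} below, (b) forces every definable function of one variable to be piecewise $C^\infty$. This fails in the structure of Le Gal and Rolin \cite{lgr}; see also Thomas \cite{thomas} for mildness. The form of the conclusion is restricted too. For the hyperbolas $xy=\e$ one cannot take $K=0$ in \eqref{eq:mild} \cite[Section~2]{bn}, and one cannot omit $E$ \cite[Section~1.1]{ccs}.

Our proofs give no useful bound on $K$. We also do not know whether $C^\infty$ cell decomposition alone implies the smooth reading of (b), or whether (c) implies (b) without polynomial boundedness.

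\section{Two elementary tools}

The letters $C,c$ denote positive constants that do not depend on the parameters of the families involved. We often drop the parameter $\lambda$. Finite sets $\Sigma\subset[0,1]$ always contain $0$ and $1$. To \emph{shrink} a definable family of intervals is to pass to a definable family of subintervals of length at least $c$.

Regular families are stable under sums, products, derivatives and composition. They are also stable under the implicit function theorem when the relevant derivative is bounded below; see \cite{komatsu} for the mild case. We will also use that the Hausdorff limits of a bounded definable family of compact sets form a definable family, and that the dimension does not increase in the limit \cite{limits}.

\subsection{Polynomial approximation}

Let $\delta>0$ be small and put $\ell=\log(1/\delta)$. A nonincreasing function $H(\delta)\ge\ell$ is \emph{slow} if $H=O(\delta^{-\e})$ for every $\e>0$ (smooth reading), or if $H\le\ell^{O(1)}$ (mild reading). A quantity is slow if it is bounded by one slow function, uniformly in all other data. Let $\deg_\delta(f;Q)$ be the least degree of a polynomial that is within $\delta$ of $f$ on $Q$.

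Products of slow functions are slow, and so is $H(\delta^C)$. Hence we may always work to accuracy $\delta^C$, and the loss of a slow factor in the accuracy is harmless. Recall Markov's inequality: $\norm{p'}\le H^2\norm p/h$ for a polynomial of degree at most $H$ on an interval of length $2h$.

\begin{Lem}\label{lem:approx}
Let $|f|\le1$ on the unit cube $Q\subset\R^m$, and let $H\ge\ell$.
\begin{enumerate}
\item[(i)] If $m=1$ and $\deg_\delta(f;J)\le H$ for all intervals $J$ of length $1/H$, then $\deg_{2\delta}(f;Q)\le CH^3$.
\item[(ii)] If $\deg_\delta f\le H$ on every segment parallel to an axis, then $\deg_{CH^m\delta}(f;Q)\le mH$.
\item[(iii)] If $f$ and the components of $\gamma:Q'\to Q$ have $\deg_\delta\le H$, then $\deg_{CH^2\delta}(f\circ\gamma;Q')\le H^2$.
\item[(iv)] A bounded family on $Q$ is regular if and only if $\deg_\delta(f;Q)$ is slow.
\end{enumerate}
\end{Lem}
\begin{proof}
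Jackson's theorem approximates a function $g$ of one variable within $(C/n)^r\norm{g^{(r)}}$ in degree $n\ge2r$. For (i) let $r=\lceil\ell\rceil$, and glue the local polynomials by a partition of unity whose $i$-th derivatives are at most $(CHr)^i$ for $i\le r$. By Markov's inequality the result has $r$-th derivative at most $(CH^3)^r$, and Jackson's theorem applies.

For (ii), interpolate at Chebyshev nodes in one variable after another. Each interpolation operator has norm $O(H)$. For (iii), move the approximation of $\gamma$ by $O(\delta)$ so that it maps into $Q$. The approximation of $f$ is $CH^2$-Lipschitz there.

A regular family has slow degree by Jackson's theorem and (ii); in the mild reading take $r=\lceil\ell\rceil$. Conversely, let $p_j$ be within $2^{-j}$ of $f$ and of degree $H_j=H(2^{-j})$. Then $\norm{D^\alpha(p_j-p_{j-1})}\le3\cdot2^{-j}(2H_j^2)^{|\alpha|}$, and summing over $j$ gives (iv).
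\end{proof}

\subsection{Bounds on derivatives}

By \cite{miller1}, a structure is polynomially bounded or defines $\exp$. Put $\Lambda(t)=1$ in the first case and $\Lambda(t)=(1+|\log t|)^2$ in the second, so that $\Lambda$ is definable. The next estimate is of a familiar kind; compare \cite{kp,bnz}.

\begin{Lem}\label{lem:der}
Let $f_\lambda:I^m\to[-1,1]$ be definable and let $N\in\N$. There is a definable family of closed nowhere dense sets $Z_\lambda\supset\partial I^m$ off which $f$ is $C^N$ and
\[
 |D^\alpha f|\le C|f|\,\Lambda(|f|)^{|\alpha|}\dist(\cdot,Z)^{-|\alpha|},\qquad|\alpha|\le N.
\]
The right side is read as $0$ where $f=0$. In particular $|D^\alpha f|\le C\dist(\cdot,Z)^{-|\alpha|}$.
\end{Lem}
\begin{proof}
Let $m=1$. Choose $Z$ so that $f,\dots,f^{(N+1)}$ have constant sign between its points, and put $d=\dist(x,Z)$. On one side of $x$ we have $|f^{(i)}|\ge|f^{(i)}(x)|$. An $i$-th finite difference therefore gives
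\[
 |f^{(i)}(x)|\le Cd^{-i}\sup\{|f(x')|:|x'-x|\le d/2\}.
\]
In the polynomially bounded case, $f$ is piecewise $a(\lambda)|x-\theta(\lambda)|^qu$ with $|u-1|<1/2$, by the preparation theorem of \cite{ds3}. After enlarging $Z$, the supremum is then at most $C|f(x)|$. In the other case, apply the displayed bound to $v=1/(1-\log|f|)$ and differentiate $|f|=e^{1-1/v}$.

For general $m$, apply this along all lines in finitely many directions, chosen so that the directional derivatives determine all $D^\alpha$ with $|\alpha|\le N$. Add the locus where $f$ is not $C^N$, and take the closure.
\end{proof}

\begin{Lem}\label{lem:mono}
Let $\rho_\lambda:I\to[0,\infty]$ be definable, with $\sup_T\rho\ge c|T|$ for every open interval $T$. Then $\rho\ge c\dist(\cdot,\Sigma_\lambda)$ for a definable family of finite sets $\Sigma_\lambda$.
\end{Lem}
\begin{proof}
Let $\rho$ be monotone between the points of $\Sigma$. Then $\rho\le\rho(x)$ on an interval of length $\dist(x,\Sigma)$ adjacent to $x$.
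\end{proof}

\section{Reduction to one variable}

\subsection{The implication (a)$\implies$(b)}\label{sec:ab}

Embed the parameter set in a cube and parametrize $(\lambda,x)\mapsto f_\lambda(x)$. For each $\lambda$ we obtain boundedly many increasing maps $\phi=\psi\circ E$ that cover $I$ up to finitely many points, with $(\phi,f\circ\phi)$ regular. One of them has $\phi'\ge c$ somewhere. Since $\phi''$ is bounded, $\phi'\ge c/2$ on one of a fixed finite list of compact intervals $T\subset I$. Hence $\psi'\ge c'$ on $E(T)$.

This last condition is definable, so we may choose such $\psi$ and $T$ definably in $\lambda$. It bounds $\phi'$ from below on $T$. Therefore $f=(f\circ\phi)\circ\phi^{-1}$ is regular on $\phi(T)$, which proves (b).

For the rest of this section we assume (b).

\subsection{From one interval to all scales}

\begin{Lem}\label{lem:scales}
For a bounded definable family $f_\lambda$ on $I$ there is a definable family of finite sets $\Sigma_\lambda$ such that $\deg_\delta(f;J)$ is slow for all intervals $J$ with $|J|\le\dist(J,\Sigma)$.
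\end{Lem}
\begin{proof}
Apply (b) to the rescaled restrictions of $f$ to all intervals $T\subset I$. We get definable intervals $J(T)\subset T$ of length $c|T|$ on which $f$ has slow degree. Let $\rho(x)$ be the supremum of $|T|$ over those $T$ for which $x$ lies in the middle third of $J(T)$. Then $\sup_T\rho\ge|T|$. By Lemma~\ref{lem:mono}, $f$ has slow degree on the interval of radius $c\dist(x,\Sigma)/6$ around any point $x$. Now use Lemma~\ref{lem:approx}(i).
\end{proof}

\subsection{Adding a variable}

A box $Q\subset I^m$ is a \emph{Whitney box} if each $y_i$ and each $1-y_i$ varies on $Q$ by a factor of at most $16$. It is \emph{$\delta$-Whitney} if these functions are also at least $\delta$. By enlarging $Q$ we may always assume that its $i$-th side is comparable to $y_i(1-y_i)$. A bounded family on $I^m$ is \emph{regular in the interior} if $\deg_\delta$ is slow on $\delta$-Whitney boxes.

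The next lemma replaces Gromov's induction on the order of the derivative. His choice of a nearly extremal curve is used just once, and is applied to the singular locus. The rest is an argument on separate regularity in the tradition of Hartogs, Bernstein and Journ\'e \cite{journe}.

\begin{Lem}\label{lem:hartogs}
Let $F_\lambda:I\times I^m\to[0,1]$ be definable. Suppose that the family $F_\lambda(x,\cdot)$, indexed by $(\lambda,x)$, is regular in the interior. There is a definable family of finite sets $\Sigma_\lambda$ such that the functions
\[
 F_\lambda(a+(b-a)x,y),\qquad (a,b)\subset I\setminus\Sigma_\lambda,
\]
form a family that is regular in the interior of $I^{m+1}$.
\end{Lem}
\begin{proof}
The case $m=0$ follows from Lemma~\ref{lem:scales}. Otherwise let $\sigma_1(y),\dots,\sigma_M(y)$ be the points that this lemma assigns to $F(\cdot,y)$. Fix one of them, $\sigma$. It is $C^1$ on a dense open definable set $\Omega$. Put $\kappa(t)=t(1-t)\Lambda(t(1-t))$ and
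\[
 \rho(x)=\inf\{\max_i\kappa(y_i)|\partial_i\sigma(y)|:\ y\in\Omega,\ \sigma(y)=x\}.
\]
Suppose $\rho<\eta$ on an interval $T$. Choose, definably in $(\lambda,T,\eta)$, a curve $\gamma:T\to\Omega$ with $\sigma(\gamma(x))=x$ along which the maximum is less than $\eta$. Apply Lemma~\ref{lem:der} to $\gamma_i$ and $1-\gamma_i$. At some point of $T$ we get $|\gamma_i'|\le C\kappa(\gamma_i)/|T|$ for all $i$, and there $1=(\sigma\circ\gamma)'\le C\eta/|T|$. So Lemma~\ref{lem:mono} gives a set $\Sigma$, which we take common to all the $\sigma_j$, with
\begin{equation}\label{eq:transv}
 \max_i\kappa(y_i)|\partial_i\sigma(y)|\ge c\dist(\sigma(y),\Sigma),\qquad y\in\Omega .
\end{equation}

Let $Q$ be $\delta$-Whitney, rescaled to the unit cube, and let $H$ be a slow bound for $\deg_\delta(F(x,\cdot);Q)$. Let $J$ be an interval with $\dist(J,\Sigma)=d$ and $|J|\le d/H'$, where $H'$ is to be chosen. Call $y\in Q$ \emph{bad} if some $\sigma_j(y)$ lies in the concentric interval $3J$, and \emph{good} otherwise.

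By \eqref{eq:transv}, at almost every bad point $|\partial_i\sigma_j|\ge cd/\ell^2$ for that $j$ and some $i$. On a line parallel to the $i$-th axis, such points fill boundedly many intervals of length at most $C\ell^2/H'$. Thus the bad set has measure at most $C\ell^2/H'$.

By Markov's inequality, a polynomial $p$ of degree at most $H$ has $|p|\ge\norm p/2$ on a cube of side $cH^{-2}$. For a suitable slow $H'$ this cube contains a good point. By duality, for each $y\in Q$ there are good points $y_s$ and numbers $c_s$ with $\sum|c_s|\le3$ such that $p(y)=\sum c_sp(y_s)$ for all such $p$. Hence
\[
 \Big|F(x,y)-\sum c_sF(x,y_s)\Big|\le4\delta\qquad\text{for all }x\in I.
\]
Each $F(\cdot,y_s)$ has slow degree on $J$, and therefore so does $F(\cdot,y)$. Parts (i) and (ii) of Lemma~\ref{lem:approx} finish the proof.
\end{proof}

\subsection{The implication (b)$\implies$(a)}\label{sec:ba}

For $i=n,\dots,0$ we cover $X$ by finitely many definable cellular $C^1$ maps $\psi:\cC\to X$ with two properties. The map $G=(\psi,F\circ\psi)$ has bounded first derivatives, and it is regular in the interior as a function of $x_{>i}$, uniformly in $x_{\le i}$. For $i=n$ this is Theorem~\ref{thm:bn} with $r=1$.

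To pass from $i$ to $i-1$ we may assume that the $i$-th factor of $\cC$ is $I$. Apply Lemma~\ref{lem:hartogs} to the components of $G$, with $\lambda=x_{<i}$. After adding points, write $\Sigma_\lambda=\{0=a_0<\dots<a_M=1\}$ with $a_j$ definable in $\lambda$. By Theorem~\ref{thm:bn}, the domain of $\lambda$ is covered by cellular maps $\chi$ such that $\chi$ and all $a_j\circ\chi$ have bounded first derivatives. Compose $\psi$ with the maps
\[
 \big(\chi,\ (1-x_i)\,a_j\circ\chi+x_i\,a_{j+1}\circ\chi,\ x_{>i}\big)\qquad\text{and}\qquad(\chi,\ a_j\circ\chi,\ x_{>i}).
\]
In the second map $0<j<M$, and the $i$-th factor of the domain is $\{0\}$. This completes the step.

At the end $G$ is Lipschitz and regular in the interior. To see that $G\circ E$ is regular, it suffices by Lemma~\ref{lem:approx} to treat one variable on an interval $T$ of length $c\ell^{-2}$. Moving the other arguments of $G$ into $[\delta,1-\delta]$ changes $G$ by $O(\delta)$. If $E(T)$ misses $[\delta,1-\delta]$, then $G\circ E$ is constant on $T$ up to $O(\delta)$. Otherwise $E(T)$ is $\delta/2$-Whitney, since the logarithmic derivatives of $E$ and $1-E$ are $O(\ell^2)$ there. Then Lemma~\ref{lem:approx}(iii) applies. This proves (a).

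\section{Polynomially bounded structures}

In this section $\cS$ is polynomially bounded.

\subsection{Normalization}

\begin{Lem}\label{lem:transfer}
Let $f_\lambda$ be a bounded, uniformly Lipschitz definable family on a cube, and let $w(\lambda)>0$ be bounded and definable. For small $\delta$, every $f_\lambda$ is within $\delta$ of some $f_{\lambda'}$ with $w(\lambda')\ge\delta^C$.
\end{Lem}
\begin{proof}
The function $\inf_\lambda\sup\{w(\lambda'):\norm{f_\lambda-f_{\lambda'}}\le\delta\}$ of $\delta$ is definable. It is positive because the family has a finite $\delta$-net. So it exceeds a power of $\delta$.
\end{proof}

This already gives (b)$\implies$(c). Take a component of one of the final maps $\psi$ of \S\ref{sec:ba}. Apply the lemma to its rescaled restrictions to Whitney boxes, with $w$ the distance from the box to the boundary. These restrictions then have slow degree, so the component is weakly regular. Such components generate $\cS$, since every definable subset of $I^n$ is a finite union of images of maps $\psi$.

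From now on we do not assume (b). The point of the next lemma is that cancellation does not destroy regularity. Put $B=[-1,1]$.

\begin{Lem}\label{lem:normal}
Let $\Phi_\lambda\not\equiv0$ be a regular definable family of functions on $B^m$. Then $\Phi/\norm\Phi$ is regular. Moreover there is $d$ such that at every point of $\frac12B^m$ some derivative of order at most $d$ has modulus at least $c\norm\Phi$.
\end{Lem}
\begin{proof}
The interpolation inequality gives $\norm{\nabla\Phi}\le C_N\norm\Phi^{1-1/N}$ for every $N$. So the definable function
\[
 R\mapsto\sup\{\norm{\Phi_\lambda}:\norm{\nabla\Phi_\lambda}\ge R\norm{\Phi_\lambda}\}
\]
decays faster than any power, and hence vanishes for large $R$. Thus $\Phi/\norm\Phi$ is uniformly Lipschitz. Lemma~\ref{lem:transfer} with $w=\norm\Phi$ shows that it has slow degree.

The closure of the normalized family in $C^\infty(B^m)$ is compact. Its members are nonzero, and they are definable because their graphs are Hausdorff limits. By \cite{miller2}, a nonzero smooth function on a connected open set that is definable in a polynomially bounded structure has no flat point. Compactness gives $d$ and $c$.
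\end{proof}

\subsection{Charts through a curve}

Let $\gamma_\lambda:I\to\R^n$ be a definable family of curves. A \emph{chart through $\gamma$} is a regular definable family $\psi_\lambda:B^m\to\R^n$ such that, after shrinking $I$, we have $\gamma=\psi\circ\eta$ for a definable family of curves $\eta$ in $\frac12B^m$. We freely split the parameter set into finitely many definable pieces.

By Lemma~\ref{lem:der} we can always shrink so that $\eta$ is uniformly Lipschitz. We can then \emph{zoom in}: replace $B^m$ by a small parallelepiped of fixed shape centered at the midpoint $p$ of $\eta$, and shrink again.

The following lemma uses the Tschirnhaus transformation as in resolution of singularities; compare \cite{rsw}. No monomials appear, because we may rescale by arbitrary functions of $\lambda$.

\begin{Lem}\label{lem:unif}
Let $\Phi$ be a regular definable family of functions on $B^m$, and let $\eta$ be a definable family of curves in $\frac12B^m$. There is a chart $\chi:B^{m'}\to B^m$ through $\eta$, with $m'\le m$, such that $|\Phi\circ\chi|\ge c\norm{\Phi\circ\chi}$ everywhere. In particular $\Phi\circ\chi$ has constant sign, possibly zero.
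\end{Lem}
\begin{proof}
The conclusion survives composition with further charts, so it extends to finitely many functions. We use induction on $m$, the cases $m=0$ and $\Phi\equiv0$ being trivial. Apply Lemma~\ref{lem:normal}, make one of finitely many linear changes of variables, and zoom in. We may then assume that $\norm\Phi=1$ and $|\partial_m^d\Phi|\ge c$ on $B^m$. We now use induction on $d$. For $d=0$ there is nothing to prove.

Fix a small constant $c_1$. If $|\partial_m^{d-1}\Phi(p)|\ge c_1$, then zooming in lowers $d$. Otherwise the equation $\partial_m^{d-1}\Phi=0$ defines a regular graph $y_m=h(y')$ near $p$. Take $z=y_m-h(y')$ as the last coordinate and rescale to $B^m$. Put $a_i(y')=\partial_z^i\Phi(y',0)$, so that $a_{d-1}=0$.

By induction on $m$, we may substitute a chart for $y'$ so that $|a_i|\ge c\norm{a_i}$ for all $i<d$. After shrinking, $z$ vanishes identically or nowhere along the curve. In the first case we restrict to $z=0$ and are done. In the second case Lemma~\ref{lem:der} lets us shrink so that $z=\e\zeta$, with $\e=\e(\lambda)$ and $|\zeta-1|\le1/4$ along the curve. On the box where $|\zeta-1|\le1/2$ we have
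\[
 \Phi=\sum_{i\le d-2}a_i\e^i\zeta^i/i!+\Phi_1,\qquad
 |\partial_\zeta^j\Phi_1|\le C|\e|^d\ \ (j\le d),\qquad
 |\partial_\zeta^{d-1}\Phi|\ge c|\e|^d .
\]
Let $M=\max_{j<d}|\partial_\zeta^j\Phi(p)|$, where $p$ is the midpoint of the current curve. Then $|\e|^d\le CM$, and therefore $|a_i\e^i|\le CM$ at $p$. Since $|a_i|\ge c\norm{a_i}$, this holds on the whole box. So $\norm\Phi\le CM$ there. Normalizing by Lemma~\ref{lem:normal} and zooming in now lowers $d$.
\end{proof}

Call a definable set $X\subset[0,1]^n$ \emph{chartable} if every definable family of curves in $X$ has a chart through it with values in $X$.

\begin{Lem}\label{lem:chartable}
Semialgebraic subsets of $[0,1]^n$ and graphs of definable weakly regular functions $I^m\to I$ are chartable. Chartable sets are closed under finite unions, products, projections, finite intersections and closure.
\end{Lem}
\begin{proof}
For a semialgebraic set, apply Lemma~\ref{lem:unif} to its defining polynomials on a larger cube. For a graph, Lemma~\ref{lem:der} lets us shrink a curve in $I^m$ until it lies in the middle half of a Whitney box. The function is regular on the rescaled box.

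For a union, shrink until the curve lies in one of the sets. Products are clear. For a projection, lift the curve by definable choice. For an intersection, take charts $\psi_1,\psi_2$ through the curve in the two sets, and apply Lemma~\ref{lem:unif} to $|\psi_1(w_1)-\psi_2(w_2)|^2$. This function vanishes on the curve $(\eta_1,\eta_2)$, hence on the whole new chart.

Finally let $\gamma$ lie in $\overline X$. Choose curves $\gamma_s$ in $X$ within $s$ of $\gamma$, definably in $(\lambda,s)$. Write $\gamma_s=\psi_s\circ\eta_s$ on intervals $J_s$ of length $c$. As $s\to0$, these data have definable pointwise limits by o-minimality. The limit of $\psi_s$ is uniform and obeys the same derivative bounds. It is a chart through $\gamma$ with values in $\overline X$.
\end{proof}

\subsection{The implication (c)$\implies$(b)}

We use Wilkie's theorem of the complement \cite[Theorem~1.8]{wilkie} in the following form. Suppose that an o-minimal structure is generated by $C^\infty$ functions on spaces $\R^m$. Consider the projections of zero sets of compositions of these functions and polynomials. Then every definable set arises from such sets by finitely many unions, intersections, projections and closures.

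Identify $\R$ with $I$ by a Nash diffeomorphism. The generators in (c), scaled to take values in $I$, become smooth functions on $\R^m$. Zero sets of their compositions are built from their graphs and semialgebraic sets by products, intersections and projections. By Lemma~\ref{lem:chartable} and Wilkie's theorem, every definable subset of $I^n$ is chartable.

Given $f_\lambda:I\to I$, take a chart through $x\mapsto(\lambda,x,f_\lambda(x))$ inside the graph of the whole family. By Lemma~\ref{lem:unif} we may assume that its first component is identically $\lambda$. Restrict the chart to a segment joining two points $\eta(x_1),\eta(x_2)$ with $x_2-x_1\ge c$. We get a regular definable family $(\phi,f\circ\phi)$ on $[0,1]$ with $\phi(1)-\phi(0)\ge c$. Inverting $\phi$ on a subinterval as in \S\ref{sec:ab} gives (b). This completes the proof of Theorem~\ref{thm:main}.

\section{The Pfaffian closure}

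Let $\cS$ be any structure satisfying (b), and let $\cS_1$ be its expansion by all Rolle leaves of $\cS$-definable $C^1$ one-forms. The Pfaffian closure is the union of the iterates of this operation \cite{spe}. By Theorem~\ref{thm:main} it is therefore enough to prove (b) for $\cS_1$.

We show that an $\cS_1$-definable function satisfies a differential equation over $\cS$ and cannot oscillate much around a polynomial. We then solve the equation approximately. A \emph{thin family} is an $\cS$-definable family of closed nowhere dense sets. We write $j^kg=(x,g,\dots,g^{(k)})$.

\subsection{Definable functions along polynomial maps}

In this subsection all families are $\cS$-definable. A \emph{gauge} on $I^m$ is a function $|y_i-a(y_{<i})|$, where the \emph{wall} $a$ is definable with values in $[0,1]$. A gauge is \emph{steady} along $\gamma:Q\to I^m$ if on $\gamma(Q)$ it is at least $\delta$ and varies by a factor of at most $4$.

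A list of gauges \emph{controls} a function $\varphi$ if $\deg_\delta(\varphi\circ\gamma;Q)$ is slow for all polynomial maps $\gamma$ of slow degree, on boxes $Q$ of bounded dimension, along which these gauges are steady. Steadiness for $\delta$ implies steadiness for $\delta^C$, so we then have any accuracy $\delta^C$. A \emph{chain} is a finite list of gauges in which each wall is controlled by the preceding gauges.

\begin{Lem}\label{lem:chain}
Every bounded definable family $\varphi$ on $I^m$ is controlled by a chain. Hence any finitely many gauges belong to a chain.
\end{Lem}
\begin{proof}
Use induction on $m$. Apply Lemma~\ref{lem:hartogs} to $y_m,\dots,y_1$ in turn, treating the earlier variables as parameters. We get finitely many walls, and the complement of their graphs is a union of sets $\{a_i(y_{<i})<y_i<b_i(y_{<i})\}$. On each of these sets $\varphi$ is regular in the interior as a function of $t_i=(y_i-a_i)/(b_i-a_i)$. For each wall, list a chain controlling it and then its gauge.

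Suppose all these gauges are steady along $\gamma$. For each wall $a$, the function $\gamma_i-a\circ\gamma$ has modulus at least $\delta$ and is within $\delta/2$ of a polynomial. So it has constant sign, and $\gamma(Q)$ lies in one of the sets above. Moreover $t\circ\gamma$ lies in a $\delta$-Whitney box. Its components have slow degree, because their denominators are at least $\delta$ and vary by a factor of at most $4$. Apply Lemma~\ref{lem:approx}(iii).
\end{proof}

\begin{Lem}\label{lem:cross}
Fix a chain, and let $\gamma:I\to I^m$ be a polynomial curve of slow degree. The set where all gauges are at least $4\delta$ is covered by a slow number of intervals on which all of them are steady.
\end{Lem}
\begin{proof}
Treat the gauges in order. On an interval where the earlier ones are steady, $\gamma_i-a\circ\gamma$ is within $\delta$ of a polynomial $p$ of slow degree. Pass to the components of the $O(\ell)$ sets $\{3\cdot2^s\delta\le|p|\le6\cdot2^s\delta\}$, $s\ge0$.
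\end{proof}

\subsection{Oscillation around a polynomial}

We use three facts from \cite{spe}, numbered as in its arXiv version. A \emph{Pfaffian set} is the intersection of an $\cS$-definable set with finitely many Rolle leaves $L_1,\dots,L_q$.
\begin{itemize}
\item The fibers of a Pfaffian set have boundedly many components (Corollary~2.7).
\item Suppose that a subfamily of the forms is a basis for all of them along a manifold. Then the components of its intersection with all the leaves are components of its intersection with the leaves of that subfamily (Lemma~1.6).
\item Every $\cS_1$-definable subset of $I^n$ is a finite union of sets $\bigcup_i\bigcap_jW(i,j)$. Here the $W(i,j)$ are projections of compact fibers of one Pfaffian set, the intersections are decreasing and the union is increasing (Section~3 and the proof of the main theorem).
\end{itemize}

\begin{Lem}\label{lem:khov}
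Let $f_\lambda:I\to\R$ be bounded and $\cS_1$-definable. There are $k,C$ and a thin family $Z_\mu\subset\R^{k+2}$ such that for each $\lambda$ some $\mu$ has the following property. If $g$ is a polynomial, $T\subset I$ is a compact interval and $j^kg(T)\cap Z_\mu=\emptyset$, then $\{x\in T:f_\lambda=g\}$ has at most $C$ components.

For this $\mu$ we have $j^kf_\lambda(x)\in Z_\mu$ whenever $f_\lambda$ is $C^k$ near $x$.
\end{Lem}
\begin{proof}
We run the Khovanskii argument of \cite[Section~2]{spe} with the jet of $g$ as an extra variable. Let $L=L_1\cap\dots\cap L_q$, in coordinates $(x,p)$. For an $\cS$-definable family $A_\mu$ put $A[g]=\{(x,p):(j^kg(x),p)\in A_\mu\}$. We claim that, after increasing $k$, there is a thin family $Z_\mu$ such that $A[g]\cap L\cap\{x\in T\}$ has boundedly many components whenever $j^kg(T)$ avoids $Z_\mu$.

Use induction on the largest dimension $e$ of a fiber of $A_\mu$ over a jet, and then on $q$. Take a $C^1$ cell decomposition, and add to $Z_\mu$ the closures of the cells in jet space that are not open. We may then assume that $A_\mu$ is a cell over an open base, on which the forms are defined and nonzero. Over a neighborhood of $T$, the set $A[g]$ is a manifold with definable coordinates $(x,\xi)$, $\xi\in\R^e$.

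The restrictions of the forms to this manifold are $\cS$-definable functions of $(\mu,j^{k+1}g(x),p)$. Increase $k$ and decompose again. Pieces with smaller fibers are handled by induction, and the others are open in $A_\mu$. So we may assume that a fixed subfamily of the forms is a basis along $A[g]$, and we discard the other forms.

If $q=e+1$, the first $q-1$ leaves cut out a curve with boundedly many components. By the Rolle property each component meets $L_q$ at most once.

Let $q\le e$. The number of components that meet $\{x\in\partial T\}$ is bounded by the first fact. Every other component contains a critical point of the restriction of $|(x,\xi)-a|^2$, for any $a\in\R^{e+1}$. Being critical is an $\cS$-definable condition on $a$, $\mu$, $p$ and a jet of $g$. For fixed $\mu$, $p$ and jet, it confines $a$ to a proper affine subspace. So we can choose $a(\mu)$ definably such that the critical set is nowhere dense in $A_\mu$. Outside a thin family of jets its fibers have dimension less than $e$, and induction proves the claim.

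Now write the graph of the family $f$ as in the third fact; it suffices to treat one set of the finite union. The claim gives sets $Z(i,j)$ from one thin family such that
\[
 \{x\in T:(\lambda,x,g(x))\in W(i,j)\}
\]
has at most $C$ components if $j^kg(T)$ avoids $Z(i,j)$. Compactify $\R^{k+2}$ to a cube and take Hausdorff limits along subsequences, first in $j$ and then in $i$. The limit belongs to a fixed thin family. If the compact set $j^kg(T)$ avoids the limit, it avoids $Z(i,j)$ for all large $i$ and then all large $j$ in the subsequences. The bound $C$ passes to decreasing intersections of compact sets and to increasing unions.

For the last assertion, suppose that $j^kf(x_0)\notin Z_\mu$. On a small interval around $x_0$, a polynomial $g$ that is $C^k$-close to $f+\e\sin Mx$ violates the bound, if $M$ is large and then $\e$ is small.
\end{proof}

\begin{Lem}\label{lem:var}
Let $F_\lambda$ be an $\cS_1$-definable family of $C^1$ functions on subintervals of $I$, with $F$ and $F'$ bounded. Let $D$ be slow. There is a slow $H$ such that
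\[
 \Var_T(F-p)\le H\big(\sup_T|F-p|+\delta\big)
\]
for every interval $T$ in the domain and every polynomial $p$ of degree at most $D$.
\end{Lem}
\begin{proof}
Adding the endpoints of $T$ to the parameters, we may take $T=I$. If $\norm p$ exceeds twice the bound for $|F|$, use $\Var p\le2D\norm p$. Otherwise the derivatives of $p$ of any fixed order are slow.

Apply Lemma~\ref{lem:khov} to $F'$. Rescale all jet coordinates except $x$ by $y\mapsto\frac12+\delta y$, and treat $\delta$ as a parameter. Inside $I^{k+2}$ the rescaled sets $Z_\mu$ lie in the zero sets of finitely many gauges. Include these gauges in a chain.

For $s\in I^{k+1}$ put $p_s=p+\delta\sum_{i=1}^{k+1}s_ix^i/i!$, and let $\gamma_s$ be the rescaled curve $j^k(p_s')$. The map $(x,s)\mapsto\gamma_s(x)$ is injective with Jacobian $\delta^{2k+2}$. A gauge is less than $\tau$ on a set of volume at most $2\tau$. So for some $s$, all gauges are at least $4\delta^{2k+3}$ along $\gamma_s$ outside a set of measure $C\delta$.

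That set contributes a slow multiple of $\delta$ to the variation. By Lemma~\ref{lem:cross} its complement is covered by a slow number of intervals on which $j^k(p_s')$ avoids $Z_\mu$. On each of them $F-p_s$ has boundedly many monotone pieces. Since $p_s-p$ is $O(\delta)$ in $C^1$, the lemma follows.
\end{proof}

\subsection{Solving the differential equation}

Let $f_\lambda:I\to I$ be $\cS_1$-definable. Take $k\ge1$ from Lemma~\ref{lem:khov} and write $j=j^k$. Shrink $I$ to intervals $J_\lambda$ on which $f$ is $C^k$ and $jf$ is bounded.

\begin{Prop}\label{prop:solve}
Let $\pi:\R^{k+2}\to\R^m$ be a coordinate projection and let $Z_\mu\subset\R^m$ be a bounded thin family. Let $\mu=\mu(\lambda)$ be $\cS_1$-definable and let $n\ge2k$. There is $b\in\N$ such that for every $B\in\N$, after shrinking $J_\lambda$, the following holds for every sufficiently large slow $H$ and all small $\delta$.

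Let $[x_0-1/H,x_0+1/H]\subset J_\lambda$ and put $\e=\min(1,\dist(\pi jf(x_0),Z_\mu))$. Then there is a polynomial $g$ of degree at most $C\ell$, with $C$ independent of $H$, such that
\[
 \norm{f-g}_{C^n}\le H^{-B}\e+\delta\qquad\text{on }|x-x_0|\le H^{-b}.
\]
\end{Prop}

This implies Theorem~\ref{thm:pfaff}. By Lemma~\ref{lem:khov} and definable choice, we can choose $\mu(\lambda)$ with $jf(J_\lambda)\subset Z_\mu$, and we may intersect $Z_\mu$ with a large closed cube. Then $\e=0$ for $\pi$ the identity. By Lemma~\ref{lem:approx}(i),(iv), $f$ is regular on the middle third of $J_\lambda$.

We prove the proposition by induction on $m$. It is important that $b$ does not depend on $B$. After shrinking, any fixed number of derivatives of $f$ are bounded. If $\e=1$, and in particular if $m=0$, a Taylor polynomial of $f$ works with $b=1$.

\subsubsection{Reduction to one hypersurface}

Decompose $Z$ according to the largest component of the normal. We get finitely many triples $(\pi',Z',\varphi)$ of the following kind. The projection $\pi'$ forgets one more coordinate $y_*$, the family $Z'\subset\R^{m-1}$ is thin and bounded, and $\varphi$ is an $\cS$-definable $C^1$ function with bounded gradient on an open set with boundary in $Z'$. Every point of $Z$ lies over one of the sets $Z'$ or on one of the graphs $y_*=\varphi$.

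Work in a large cube and extend $\varphi$ by zero. Choose a chain controlling $\varphi$. Enlarge $Z'$ so that it contains the zeros of the gauges, and so that Lemma~\ref{lem:der} holds off $Z'$ to order $n+2$ for $\varphi$ and the gauges.

Let $b'\ge3k+1$ be an exponent given by induction for all the $Z'$, with $n+k$ in place of $n$. Take the triple belonging to a point of $Z$ nearest to $\pi jf(x_0)$, and put $\Delta=\min(1,\dist(\pi'jf(x_0),Z'))$. Set
\begin{gather*}
 b_2=b'+3+3k(k+1)^2,\qquad b=b_2+1,\\
 B_1=2kb_2+5k+7,\qquad N=B+nb_2+k+1,\\
 \theta=H^{-3k},\qquad\eta=\delta^2,\qquad R=H^{-2}\Delta,\qquad A=H^{-B_1}\Delta .
\end{gather*}
By induction there is $g$ with $\norm{f-g}_{C^{n+k}}\le H^{-B}A+\eta$ on $J_1=\{|x-x_0|\le H^{-b'}\}$. If $\e\ge A$ or $\Delta\le\delta$, we are done.

So assume $\e<A$ and $\Delta>\delta$. Then $\eta\le A$, and the nearest point lies on the graph of $\varphi$. Put $u=f-g$. After adding a polynomial of degree $k$ to $g$ we have
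\[
 u(x_0)=\dots=u^{(k)}(x_0)=0,\qquad\norm u_{C^{n+k}(J_1)}\le CA.
\]

Let $\Phi=y_*-\varphi\circ\pi'$, a function of the jet $(x,U_0,\dots,U_k)$. Put $e=\Phi(jf)$ and $a_i=\partial_{U_i}\Phi(jf)$, so that $|e(x_0)|\le C\e$. Let $h$ be any of the functions $e$, $a_i$, $\dist(\pi'jf,Z')$, or a gauge evaluated at $\pi'jf$. These form finitely many bounded $\cS_1$-definable families, independent of $x_0$. By Lemma~\ref{lem:der}, after shrinking we have
\begin{equation}\label{eq:prep}
 |h^{(s)}|\le H^s(|h|+\eta)\quad(1\le s\le N),\qquad
 |h-h(x_0)|\le2\theta(|h(x_0)|+\eta)\ \text{ on }J_1 ,
\end{equation}
where the second bound follows from the first. In particular $e'=\partial_x\Phi+\sum a_if^{(i+1)}$ is small. One partial derivative of $\Phi$ equals $1$, so $\max_i|a_i(x_0)|\ge c$.

\subsubsection{A polynomial equation}

On $Q=J_1\times[-R,R]^{k+1}$ put $\Psi(x,U)=\Phi(jg(x)+(0,U))$. The point $\pi'(jg(x)+(0,U))$ is within $CR$ of $\pi'jf(x)$. So by \eqref{eq:prep} it is at distance at least $\Delta/2$ from $Z'$. There the gauges are at least $c\Delta$, and their logarithmic gradients are at most $C\ell^2/\Delta$. Together with \eqref{eq:prep}, this shows that they are steady on $Q$, with $\eta$ in place of $\delta$.

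Thus $\Psi$ is approximated to any fixed power of $\delta$ by a polynomial $P$ of slow degree. This degree bound does not involve $H$, so we may assume $\deg P\le H$. The sides of $Q$ are at least $\delta^2$, and the derivatives of $\Psi$ and $P$ of order $n+2$ are at most $\delta^{-C}$. By interpolation we may therefore arrange that
\[
 \norm{P-\Psi}_{C^{n+1}(Q)}\le\eta .
\]
Since $\Psi(ju)=e$, we have $|P(x,0)|\le CA$ and $|P|\le CR$. Markov's inequality gives
\begin{equation}\label{eq:markov}
 |\partial_x^s\partial_U^\beta P|\le CR\,H^{(b'+2)s}(H^2/R)^{|\beta|}.
\end{equation}
Combining this with \eqref{eq:prep}, we get on $J_1$
\begin{equation}\label{eq:lin}
 |\partial_{U_i}P(x,0)-a_i(x_0)|\le C\theta|a_i(x_0)|+CH^{6-B_1}.
\end{equation}

Two nonzero numbers among the $|a_i(x_0)|\rho^{-i}$ have ratio in $[\theta,1/\theta]$ only for $\log\rho$ in an interval of length at most $6k\log H$. So there are $\rho\in[H^{-b_2},H^{-b'-3}]$ and an index $\nu$ such that, with $M=a_\nu(x_0)\rho^{-\nu}$ and $c_i=a_i(x_0)\rho^{-i}/M$,
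\[
 c_\nu=1,\qquad|c_i|\le\theta\ \ (i\ne\nu),\qquad|M|\ge c.
\]
Let $\tilde e$ be the Taylor polynomial of $e$ at $x_0$ of degree $N-1$. Substitute $x=x_0+\rho t$ and put
\[
 G(t,V)=M^{-1}\big(P(x,V_0,\rho^{-1}V_1,\dots,\rho^{-k}V_k)-\tilde e(x)\big)=\sum_\beta G_\beta(t)V^\beta .
\]
Let $v(t)=u(x)$, and from now on take jets with respect to $t$. By \eqref{eq:prep},
\begin{equation}\label{eq:res}
 \norm{G(jv)}_{C^n[-1,1]}\le C\e_1,\qquad \e_1:=H^{-N}\e+\eta.
\end{equation}

\subsubsection{An approximate solution}

Let $|\cdot|_1$ be the sum of the moduli of the coefficients of a polynomial in $t$. For a polynomial of degree at most $H$ it is at most twice the supremum on $J_1$, by Markov's inequality and $\rho\le H^{-b'-3}$. Hence $|G_0|_1\le CA$. By \eqref{eq:lin}, the coefficient of $V_i$ is within $C\theta$ of $c_i$ in this norm. By \eqref{eq:markov}, $|G_\beta|_1\le CR(H^2\rho^{-k}/R)^{|\beta|}$. The choice of $B_1$ gives
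\begin{equation}\label{eq:small}
 H^{2k+4}\rho^{-2k}A/R\le\theta/H .
\end{equation}

Let $D=\lceil10\ell\rceil\le H$. For a polynomial $y$ of degree at most $D$, let $\tilde v$ be its $\nu$-fold integral from $0$. Then $|\tilde v^{(i)}|_1\le H^k|y|_1$ for $i\le k$. Consider the map
\[
 y\mapsto y-[G(j\tilde v)]_{\le D},
\]
where the bracket is truncation to degree $D$. It sends $0$ to a polynomial of norm at most $CA$. On a ball of radius $O(A)$ its Lipschitz constant is $O(\theta H^k)$, by the bounds above and \eqref{eq:small}. So it has a fixed point of norm $O(A)$.

For this fixed point $G(j\tilde v)$ has norm at most $1$ and no terms of degree at most $D$. Therefore
\begin{equation}\label{eq:res2}
 \norm{G(j\tilde v)}_{C^n[-1/2,1/2]}\le CD^n2^{-D}\le\eta .
\end{equation}
Put $w=v-\tilde v$. Then $w^{(i)}(0)=0$ for $i<\nu$, and $\norm w_{C^{n+k}[-1/2,1/2]}\le CA$. It remains to show that $w$ is much smaller than this.

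\subsubsection{Finishing the proof: absence of oscillation}

Put $\norm Y_*=\sup_{|t|\le1/2}\eta^{4|t|}|Y(t)|$. Let $Y$ be a combination of $w,\dots,w^{(n+k-1)}$ with bounded complex coefficients, and let $\zeta$ be complex with $|\zeta|\le2H^{-3}$. We claim that
\begin{equation}\label{eq:first}
 \norm Y_*+\norm{\zeta Y'}_*\le CH\norm{Y-\zeta Y'}_*+C\eta .
\end{equation}

The real and imaginary parts of $Y$ have the form $F-p$. Here $F$ is a combination of derivatives of $f$ with bounded coefficients, and $\deg p\le C\ell$. By Lemma~\ref{lem:var} we may assume that $\Var_TY\le H(\sup_T|Y|+\eta)$ on every interval $T$.

Let $\zeta\ne0$, $W=Y-\zeta Y'$ and $|t_0|\le1/4$. Let $T$ be an interval of length $8H|\zeta|$ with endpoint $t_0$ on which $\operatorname{Re}((t-t_0)/\zeta)\ge0$. Variation of constants gives $|Y(t_0)|\le|Y(t)|+8H\sup_T|W|$ for $t\in T$. Average this over $T$, using $|Y|\le|W|+|\zeta Y'|$. We obtain
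\[
 |Y(t_0)|\le(8H+1)\sup_T|W|+\tfrac18\big(\sup_T|Y|+\eta\big).
\]
The weight varies by a factor of at most $2$ on $T$, and it is at most $\eta$ for $|t|\ge1/4$. Taking the weighted supremum bounds $\norm Y_*$. Since $\zeta Y'=Y-W$, this proves \eqref{eq:first}.

Let $X=\max\{\norm{c_iw^{(i+s)}}_*:i\le k,\ s\le n\}$. Integrating from $0$ shows that $\norm{w^{(s)}}_*\le X$ for all $s\le n+\nu$. Taylor's formula at $jv$ gives
\[
 G(jv)-G(j\tilde v)=\sum_i\alpha_iw^{(i)}+\sum_{i,i'}q_{ii'}w^{(i)}w^{(i')},\qquad\alpha_i=\partial_{V_i}G(jv).
\]
Since $\partial_{U_i}\Psi(ju)=a_i$, the bounds \eqref{eq:prep} give $\norm{\alpha_i-c_i}_{C^n}\le\theta|c_i|+C\rho^{-k}\eta$. By \eqref{eq:markov} and \eqref{eq:small}, $\norm{q_{ii'}}_{C^n}\le CH^4\rho^{-2k}/R\le\theta/A$.

Differentiate the identity $s\le n$ times. Since $n\ge2k$, each quadratic term contains a derivative of $w$ of order at most $n$, and the other derivative of $w$ in it is $O(A)$. The linear terms with $i<\nu$ have $|c_i|\le\theta$. So \eqref{eq:res} and \eqref{eq:res2} yield
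\[
 \Big\Vert\sum_{i\ge\nu}c_iw^{(i+s)}\Big\Vert_*\le C(\e_1+\theta X).
\]

Factor $\sum_{i\ge\nu}c_i\partial^{i-\nu}=\prod_l(1-\zeta_l\partial)$. Then $|\zeta_l|\le2\theta^{1/k}=2H^{-3}$. By \eqref{eq:first} we may replace the factors, one at a time, by $1$ or by $\zeta_l\partial$. Each replacement costs a factor $CH$ and an error $C\eta$. Every $c_i\partial^{i-\nu}$ with $i\ge\nu$ is a signed sum of the resulting products. Hence $X\le CH^k(\e_1+\theta X)$, and so $X\le CH^k\e_1$.

For $|t|\le1/H$ the weight is bounded below. Thus on $|x-x_0|\le H^{-b}$ we have
\[
 \big\Vert f-g-\tilde v((x-x_0)/\rho)\big\Vert_{C^n}\le C\rho^{-n}H^k(H^{-N}\e+\eta)\le H^{-B}\e+\delta .
\]
The approximating polynomial has degree $O(\ell)$. This proves Proposition~\ref{prop:solve}, and with it Theorem~\ref{thm:pfaff}.

\end{document}
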